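\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\geq{\geqslant}
\def\leq{\leqslant}

\begin{document}

\title{On the number of lines on a smooth surface in $\mathbb P^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth complex surface of degree $d\geq 3$ in $\mathbb P^3$ contains at most $9d^2-19d+3$ lines. The bounds of Salmon--Clebsch, Segre and Bauer--Rams all have leading term $11d^2$. Our bound comes from an inequality involving both the lines and the planar points of the surface, which is sharp for $d=3,4,6,12$.
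\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We work over $\mathbb C$. Let $S\subset\mathbb P^3$ be a smooth surface of degree $d\geq 3$. A line on $S$ has self--intersection $2-d<0$, so $S$ contains a finite number $N(S)$ of lines. Let $N_d$ be the maximum of $N(S)$ over all smooth surfaces of degree $d$. This paper is concerned with a classical question.

\begin{problem}\label{prob:main}
Determine $N_d$, or at least its asymptotic behaviour as $d\to\infty$.
\end{problem}

Every smooth cubic has $27$ lines. The equality $N_4=64$ was stated by B.~Segre \cite{Se}, whose proof was completed by Rams and Sch\"utt \cite{RS1}; see also \cite{DIS}. For any $d$, the Fermat surface has $3d^2$ lines. Better examples are known in a few degrees: $N_6\geq 180$, $N_8\geq 352$, $N_{12}\geq 864$ and $N_{20}\geq 1600$ (see \cite{CHM,BS}).

The first general upper bound goes back to Salmon and Clebsch \cite{Sa,Cl}. All lines of $S$ lie in the \emph{flecnodal curve}, which is cut out by a surface of degree $11d-24$, so that $N_d\leq d(11d-24)$. Segre \cite{Se} lowered this to $(d-2)(11d-6)$, and Bauer and Rams \cite{BR} to
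\begin{equation}\label{eq:BR}
N_d\leq 11d^2-30d+18.
\end{equation}
For quintics, Rams and Sch\"utt \cite{RS2} obtained $N_5\leq 127$. As far as we know, \eqref{eq:BR} is the best bound available for $d\geq 6$, and it has remained open whether the coefficient $11$ of Salmon and Clebsch can be lowered at all.

We show that it can. In Corollary \ref{cor:bound} we prove that
\begin{equation}\label{eq:intro}
N_d\leq \frac{d(27d^2-94d+84)}{3d-4}\leq 9d^2-19d+3\qquad\text{for all } d\geq 3.
\end{equation}
This is smaller than \eqref{eq:BR} for every $d\geq 4$, and it improves on all the bounds above for every $d\geq 6$. It does not determine $N_d$, nor the asymptotic constant, which now lies between $3$ and $9$.

Our main result, Theorem \ref{thm:main}, is more precise than \eqref{eq:intro}. It contains a non--negative correction term for each \emph{planar point} of $S$, i.e., for each point at which the tangent plane section has multiplicity at least $3$. In this form the inequality is an equality for all cubics, for Schur's quartic with $64$ lines, for the sextic with $180$ lines and for the surface of degree $12$ with $864$ lines. It is also asymptotically an equality for Fermat surfaces (see Proposition \ref{prop:sharp}).

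The proof goes as follows. The classical bound counts the points in which the lines meet a plane section. We count instead the points in which they meet the curve $\Gamma\in|\mathcal O_S(3d-4)|$ swept out by the flexes of a general pencil of plane sections. At a general point of $\Gamma$ the two asymptotic directions of $S$ can be told apart, because one of them is tangent to the curve of the pencil. Accordingly, the equation of the flecnodal curve splits on $\Gamma$ into two factors. A line of $S$ is transversal to all planes of the pencil, so only the second factor is relevant to it. This factor has about $27d^3$ zeros, out of a total of about $33d^3$, and each line accounts for $3d-4$ of them.

The second asymptotic tangents along a single line of $S$ already play a role in \cite{Se} and \cite{RS1,RS2}. Here they are followed along a moving curve, which meets all the lines at once.

Section \ref{sec:asym} collects what we need on asymptotic directions. In Section \ref{sec:flex} we construct $\Gamma$ and count the zeros of the second factor. In Section \ref{sec:local} we check that the contributions of different lines add up, also at the planar points, through which $\Gamma$ is forced to pass. The bound and the examples are in Section \ref{sec:bound}.

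\section{Asymptotic directions and flecnodes}\label{sec:asym}

From now on $S=\{F=0\}\subset\mathbb P^3$ is a smooth surface of degree $d\geq 3$, and $D\subset S$ is the reduced union of its lines. One has $K_S\cong\mathcal O_S(d-4)$ and $c_2(S)=d(d^2-4d+6)$. The wedge product gives an isomorphism
$$
\Omega_S\cong T_S(d-4),\qquad \theta\longmapsto\theta^\sharp,
$$
such that $\theta(\theta^\sharp)=0$ for every local $1$--form $\theta$.

\subsection{The quadratic and the cubic form}\label{ssec:forms}

Let $\ell$ be a non--zero linear form, and let $F_\ell=F/\ell^d$ be the equation of $S$ in the affine space $\{\ell\neq 0\}$. For a point $q$ of $S$ in this space and a tangent vector $\xi$ to $S$ at $q$, write
\begin{equation}\label{eq:taylor}
F_\ell(q+t\xi)=t^2Q_\ell(\xi)+t^3C_\ell(\xi)+O(t^4).
\end{equation}
If $\ell'$ is another linear form, then $F_{\ell'}=uF_\ell$ with $u=(\ell/\ell')^d$, and the two affine parameters on the tangent line agree to first order at $q$. Hence
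\begin{equation}\label{eq:trans}
Q_{\ell'}=u\,Q_\ell,\qquad C_{\ell'}=u\,(C_\ell+\theta\, Q_\ell),
\end{equation}
where $\theta$ is a regular $1$--form on $S\cap\{\ell\ell'\neq 0\}$.

Thus the forms $Q_\ell$ glue to the \emph{second fundamental form}
$$
Q\in H^0\bigl(S,(\operatorname{Sym}^2\Omega_S)(d)\bigr),
$$
whereas the $C_\ell$ define a cubic form $C$ with values in $\mathcal O_S(d)$ only modulo multiples of $Q$. This ambiguity disappears on the zeros of $Q$. More precisely, \eqref{eq:trans} implies at once:

\begin{lemma}\label{lem:cubic}
Let $Y$ be a locally closed subscheme of $S$, and let $w$ be a section of $T_S(n)|_Y$ such that $Q(w)=0$ on $Y$. Then $C(w)$ is a well defined section of $\mathcal O_Y(d+3n)$.
\end{lemma}

\begin{definition}\label{def:points}
A non--zero tangent vector $\xi$ is \emph{asymptotic} if $Q(\xi)=0$. A point $p\in S$ is \emph{parabolic} if $Q_p$ is degenerate, \emph{planar} if $Q_p=0$, and a \emph{flecnode} if there is an asymptotic vector $\xi$ at $p$ with $C(\xi)=0$.

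We denote by $\mu_p\geq 2$ the multiplicity at $p$ of the section of $S$ with its tangent plane at $p$, and by $k_p$ the number of lines of $S$ through $p$. If $\mu_p=k_p=d$, we call $p$ a \emph{star point}.
\end{definition}

The lines of $S$ through $p$ lie in the tangent plane, so $k_p\leq\mu_p$. By \eqref{eq:taylor}, both $Q$ and $C$ vanish on the tangent vectors to a line of $S$.

\subsection{Local coordinates}\label{ssec:coord}

Given $p\in S$, choose affine coordinates $(x,y,z)$ centred at $p$ such that the tangent plane at $p$ is $z=0$. Near $p$ the surface is the graph of a holomorphic function $f(x,y)$ of order $\mu_p$, and its affine equation is $u\cdot(z-f)$, with $u$ a unit. We use $x,y$ as local coordinates on $S$, and we denote by $\mathfrak m$ the maximal ideal of $\mathbb C\{x,y\}$. Expanding as in \eqref{eq:taylor}, we find
$$
Q=-\frac u2\, d^2f,\qquad C\equiv-\frac u6\, d^3f \pmod Q,
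$$
where $d^jf$ is the form given by the derivatives of $f$ of order $j$. In particular:
\begin{itemize}
\item[(i)] the coefficients of $Q$ lie in $\mathfrak m^{\mu_p-2}$, and $p$ is planar if and only if $\mu_p\geq 3$;
\item[(ii)] if $\mu_p\geq 3$, then $C$ has a representative with coefficients in $\mathfrak m^{\mu_p-3}$;
\item[(iii)] the curve $D$ has local equation $\lambda_1\cdots\lambda_{k_p}=0$, where the $\lambda_i$ are pairwise non--proportional linear forms in $x,y$.
\end{itemize}
Statements (i) and (ii) hold in any local frame of $T_S$.

\subsection{The special points}

We will use the following classical result, for which we refer to \cite{Ko} and \cite[Chapter 11]{EH}.

\begin{theorem}[Monge--Salmon--Cayley]\label{thm:MSC}
If the general point of an irreducible complex surface in $\mathbb P^3$ is a flecnode, then the surface is covered by lines.
\end{theorem}

\begin{lemma}\label{lem:B}
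The surface $S$ has finitely many planar points. The set $B$ of points of $S$ which are parabolic or flecnodes is closed of dimension at most $1$. It contains $D$ and all planar points.
\end{lemma}

\begin{proof}
The Gauss map of $S$ is given by the partial derivatives of $F$, which have no common zero. Hence it is a finite morphism. Its differential at $p$ has the same kernel as $Q_p$. So $Q$ is non--degenerate at the general point of $S$. Moreover $Q$ cannot vanish along a curve, because the Gauss map would contract that curve.

The flecnodes form the image of the closed subset $\{Q=C=0\}$ of the projectivized tangent bundle. This image is not all of $S$ by Theorem \ref{thm:MSC}, since $S$ contains finitely many lines. The last assertion follows from the definitions.
\end{proof}

\section{The curve of flexes of a pencil of plane sections}\label{sec:flex}

\subsection{The choice of the pencil}

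Let $\Lambda=\{\ell_0=\ell_1=0\}$ be a line in $\mathbb P^3$. The pencil of planes through $\Lambda$ determines a twisted $1$--form and a twisted vector field
$$
\omega=(\ell_0\,d\ell_1-\ell_1\,d\ell_0)|_S\in H^0(S,\Omega_S(2)),\qquad v=\omega^\sharp\in H^0(S,T_S(d-2)).
$$
The zero set $Z$ of $\omega$ consists of $S\cap\Lambda$ and of the points of $S$ whose tangent plane contains $\Lambda$. At a point $p\notin Z$, the vector $v(p)$ spans the tangent line to $S$ at $p$ which meets $\Lambda$. We define $\Gamma\subset S$ as the zero scheme of
$$
Q(v)\in H^0(S,\mathcal O_S(3d-4)).
$$

\begin{lemma}\label{lem:general}
If $\Lambda$ is general, then:
\begin{itemize}
\item[(a)] $Z\cap B=\emptyset$, all zeros of $\omega$ are simple, and their number is $d(d^2-2d+2)$;
\item[(b)] $\omega$ does not vanish on any non--zero tangent vector to a line of $S$;
\item[(c)] $\Gamma$ is a curve with no component contained in $B$, and every point $p\in\Gamma$ with $k_p\geq 2$ is planar.
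\end{itemize}
\end{lemma}

\begin{proof}
The lines meeting $B$, and the lines lying in the tangent plane to $S$ at some point of $B$, form families of dimension at most $3$. So $Z\cap B=\emptyset$ for a general $\Lambda$. We may also assume that $\Lambda$ is transversal to $S$.

At a point of $S\cap\Lambda$ the form $\omega$ is, in suitable local coordinates, $x\,dy-y\,dx$. At any other point $p\in Z$ it is a unit times the differential of $\ell_1/\ell_0$ or of $\ell_0/\ell_1$. The Hessian of this function at $p$ is a non--zero multiple of $Q_p$, which is non--degenerate since $p\notin B$. Thus all zeros are simple, and their number is
$$
c_2(\Omega_S(2))=d(d^2-4d+6)+2d(d-4)+4d=d(d^2-2d+2).
$$
This proves (a).

A line $L\subset S$ is contained in $B$, hence is disjoint from $\Lambda$. So $\ell_0,\ell_1$ are homogeneous coordinates on $L$, which gives (b).

As for (c), by Lemma \ref{lem:B} we can choose a finite non--empty set $\Sigma$ of non--planar points of $S$ which meets every $1$--dimensional component of $B$ and contains all non--planar singular points of $D$. At each $p\in\Sigma$ there are at most two asymptotic tangent lines, and a general $\Lambda$ meets neither of them. Hence $Q(v)$ does not vanish at $p$. So $\Gamma\cap\Sigma=\emptyset$, and (c) follows.
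\end{proof}

We fix such a line $\Lambda$ and set $\Gamma^\circ=\Gamma\setminus Z$. We will not need to know whether $\Gamma$ is reduced or irreducible.

\subsection{The second asymptotic direction}\label{ssec:second}

Near a point of $\Gamma^\circ$, trivialize $\mathcal O_S(1)$ and complete $v$ to a frame $v,e$ of $T_S$ with $\omega(e)=1$. On a tangent vector $av+be$ one has $\omega=b$ and
\begin{equation}\label{eq:Q}
Q=\gamma a^2+\beta ab+\alpha b^2,
\end{equation}
where $\alpha,\beta,\gamma$ are regular functions and $\gamma=Q(v)$ is a local equation of $\Gamma$. So on $\Gamma^\circ$ the form $Q$ is divisible by $\omega$. The quotient is unique, hence it is defined globally:
$$
Q|_{\Gamma^\circ}=\omega\cdot\eta,\qquad \eta\in H^0\bigl(\Gamma^\circ,\Omega_S(d-2)|_{\Gamma^\circ}\bigr).
$$
Put $w=\eta^\sharp$. This is a section of $T_S(2d-6)|_{\Gamma^\circ}$, and $Q(w)=\omega(w)\eta(w)=0$. By Lemma \ref{lem:cubic} we obtain a section
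$$
G:=C(w)\in H^0\bigl(\Gamma^\circ,\mathcal O_{\Gamma^\circ}(7d-18)\bigr).
$$
In the above frame $\eta=\beta a+\alpha b$, so $w$ is a unit times $\alpha v-\beta e$. Hence, writing any local representative of $C$ as a binary cubic $C(a,b)$, we have
\begin{equation}\label{eq:G}
G=(\text{unit})\cdot C(\alpha,-\beta)\quad\text{on }\Gamma.
\end{equation}

\subsection{The zeros of $G$}

For $p\in\Gamma^\circ$ we denote by $i_p$ the length of $\mathcal O_{\Gamma,p}/(G)$.

\begin{proposition}\label{prop:count}
The section $G$ has finitely many zeros, and
$$
\sum_{p\in\Gamma^\circ} i_p=d(27d^2-94d+84).
$$
\end{proposition}

\begin{proof}
Let $p\in\Gamma^\circ\setminus B$. Since $Q_p\neq 0$, the vector $w(p)$ is non--zero. It is asymptotic, and $p$ is not a flecnode, so $G(p)\neq 0$. By Lemma \ref{lem:general}, (c), the set $\Gamma\cap B$ is finite, whence the first assertion.

\begin{claim}\label{cl:poles}
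Every point $p\in Z$ is a node of $\Gamma$, and $G$ has a pole of order $3$ on each of the two branches of $\Gamma$ at $p$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:poles}]
By Lemma \ref{lem:general}, (a), the two components of $v$ in a local frame are local coordinates at $p$, and $Q_p$ is non--degenerate. So $Q(v)$ has a non--degenerate critical point at $p$, i.e., $\Gamma$ has a node there.

Let $t$ be a local parameter on one of the branches. The restrictions to this branch of $\omega$ and $v$, as sections of $\Omega_S(2)$ and $T_S(d-2)$, are of the form $t\omega_0$ and $tv_0$, with $\omega_0$ and $v_0$ non--zero at $p$. From $Q(v_0)=0$ we get $Q=\omega_0\eta_0$ along the branch, with $\eta_0$ regular and non--zero at $p$. Therefore $\eta=t^{-1}\eta_0$ and
$$
G=t^{-3}\,C(\eta_0^\sharp).
$$
The vector $\eta_0^\sharp(p)$ is asymptotic and $p$ is not a flecnode, so $C(\eta_0^\sharp)$ does not vanish at $p$.
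\end{proof}

Let $\Gamma'$ be obtained from $\Gamma$ by separating the branches at the points of $Z$. It is a projective curve without embedded points, on which $\mathcal O(7d-18)$ has degree $d(3d-4)(7d-18)$. We view $G$ as a rational section of this line bundle. By Claim \ref{cl:poles} its poles have total order $6|Z|$. Hence
$$
\sum_{p\in\Gamma^\circ} i_p=d(3d-4)(7d-18)+6d(d^2-2d+2)=d(27d^2-94d+84).\qedhere
$$
\end{proof}

\section{The contribution of the lines}\label{sec:local}

Since $D\subset B$, Lemma \ref{lem:general} shows that $\Gamma\cap D$ is a finite subset of $\Gamma^\circ$. All planar points also lie on $\Gamma^\circ$. In this section we compare $i_p$ with the intersection multiplicity $(\Gamma\cdot D)_p$.

\begin{proposition}\label{prop:local}
For every $p\in\Gamma^\circ$ one has
$$
i_p\geq(\Gamma\cdot D)_p+(\mu_p-2)(4\mu_p-9-k_p).
$$
\end{proposition}

\begin{proof}
Write $\mu=\mu_p$ and $k=k_p$. By Lemma \ref{lem:general}, (c), either $\mu=2$ and $k\leq 1$, or $\mu\geq 3$ and $k\leq\mu$.

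We use the coordinates of Section \ref{ssec:coord} and the frame $v,e$ of Section \ref{ssec:second}. Let $L_i=\{\lambda_i=0\}$, for $i=1,\dots,k$, be the lines through $p$, and set $\lambda=\lambda_1\cdots\lambda_k$, with $\lambda=1$ if $k=0$. Fix a local representative of $C$, with coefficients in $\mathfrak m^{\mu-3}$ if $\mu\geq 3$, and consider the function
$$
g=C(\alpha,-\beta)\in\mathbb C\{x,y\}.
$$
By \eqref{eq:G} we have $i_p=I(\gamma,g)$, where $I$ denotes the intersection multiplicity at $p$. Recall that $\alpha,\beta,\gamma\in\mathfrak m^{\mu-2}$. In particular $g\in\mathfrak m^{4\mu-9}$ if $\mu\geq 3$.

\begin{claim}\label{cl:line}
For each $i$ there is a germ of holomorphic function $h_i$ on $L_i$ at $p$ such that $g|_{L_i}=h_i\cdot\gamma|_{L_i}$. If $\mu\geq 3$, then $h_i$ has order at least $3\mu-7$ at $p$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:line}]
We restrict all functions to $L_i$. By Lemma \ref{lem:general}, (b), the tangent bundle of $L_i$ is spanned near $p$ by a vector field $sv+e$, with $s$ holomorphic. Both $Q$ and $C$ vanish on it. By \eqref{eq:Q}, the vanishing of $Q$ reads
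$$
\alpha+s\beta=-s^2\gamma.
$$
The vanishing of $C$ gives a factorization
$$
C(a,b)=(a-sb)\,R(a,b),
$$
where $R$ is a binary quadric whose coefficients lie in the ideal generated by those of $C$. Hence
$$
g=(\alpha+s\beta)\,R(\alpha,-\beta)=-s^2R(\alpha,-\beta)\,\gamma,
$$
and we take $h_i=-s^2R(\alpha,-\beta)$. If $\mu\geq 3$, its order is at least $(\mu-3)+2(\mu-2)=3\mu-7$.
\end{proof}

\begin{claim}\label{cl:glue}
There is $h\in\mathbb C\{x,y\}$ such that $h|_{L_i}=h_i$ for all $i$. If $\mu\geq 3$, one can choose $h\in\mathfrak m^{3\mu-7}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:glue}]
If $\mu=2$ there is at most one line, and the assertion is clear. Let $\mu\geq 3$. The product $\pi_i=\prod_{j\neq i}\lambda_j$ vanishes on $L_j$ for $j\neq i$, and has order exactly $k-1$ on $L_i$. Since
$$
3\mu-7\geq\mu-1\geq k-1,
$$
the quotient $h_i/\pi_i$ is holomorphic on $L_i$, of order at least $3\mu-6-k$. Extend it to a function $u_i\in\mathfrak m^{3\mu-6-k}$. Then $h=\sum_i u_i\pi_i$ has the required properties.
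\end{proof}

By the two claims, $g-h\gamma$ vanishes on each $L_i$. So there is $r\in\mathbb C\{x,y\}$ with
$$
g=h\gamma+\lambda r,
$$
and therefore
$$
i_p=I(\gamma,\lambda)+I(\gamma,r)=(\Gamma\cdot D)_p+I(\gamma,r).
$$
This proves the proposition if $\mu=2$. If $\mu\geq 3$, both $g$ and $h\gamma$ lie in $\mathfrak m^{4\mu-9}$. Hence $r\in\mathfrak m^{4\mu-9-k}$, and $I(\gamma,r)\geq(\mu-2)(4\mu-9-k)$.
\end{proof}

\section{The bound and its extremal cases}\label{sec:bound}

\subsection{The main inequality}

We now put together the global count and the local estimate.

\begin{theorem}\label{thm:main}
Let $S\subset\mathbb P^3$ be a smooth complex surface of degree $d\geq 3$. Then
\begin{equation}\label{eq:main}
(3d-4)\,N(S)+\sum_{p}(\mu_p-2)(4\mu_p-9-k_p)\leq d(27d^2-94d+84),
\end{equation}
where the sum runs over the planar points of $S$. The term of the sum corresponding to $p$ is at least $3(\mu_p-2)(\mu_p-3)\geq 0$.
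\end{theorem}

\begin{proof}
Since $\Gamma\in|\mathcal O_S(3d-4)|$, one has $\Gamma\cdot D=(3d-4)N(S)$. Sum the inequality of Proposition \ref{prop:local} over $\Gamma^\circ$, which contains $\Gamma\cap D$ and all planar points, and apply Proposition \ref{prop:count}. This gives \eqref{eq:main}. The last assertion follows from $k_p\leq\mu_p$ and $\mu_p\geq 3$.
\end{proof}

\begin{corollary}\label{cor:bound}
For every $d\geq 3$ one has
$$
N_d\leq\frac{d(27d^2-94d+84)}{3d-4}\leq 9d^2-19d+3.
$$
In particular $\limsup_{d\to\infty}N_d/d^2\leq 9$.
\end{corollary}

\begin{proof}
The first inequality is obtained by dropping the sum in \eqref{eq:main}. The second follows from
$$
(3d-4)(9d^2-19d+3)-d(27d^2-94d+84)=(d-3)(d+4).\qedhere
$$
\end{proof}

The bound \eqref{eq:BR} exceeds $9d^2-19d+3$ by $(d-3)(2d-5)$. Here are some values.

\begin{center}
\begin{tabular}{l|rrrrrrr}
$d$ & 6 & 7 & 8 & 9 & 10 & 12 & 20\\ \hline
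examples quoted in Section 1 & 180 & 147 & 352 & 243 & 300 & 864 & 1600\\
Corollary \ref{cor:bound} & 210 & 308 & 424 & 557 & 709 & 1066 & 3215\\
Bauer--Rams \cite{BR} & 234 & 347 & 482 & 639 & 818 & 1242 & 3818
\end{tabular}
\end{center}

\medskip

Each star point contributes $3(d-2)(d-3)$ to the sum in \eqref{eq:main}. In view of the identity
\begin{equation}\label{eq:id}
d(27d^2-94d+84)=(3d-4)\,d(7d-12)+2d\cdot 3(d-2)(d-3),
\end{equation}
Theorem \ref{thm:main} has also the following consequence.

\begin{corollary}\label{cor:star}
A smooth surface of degree $d\geq 3$ with at least $2d$ star points contains at most $d(7d-12)$ lines.
\end{corollary}

\subsection{Surfaces for which equality holds}

The surfaces below, and their lines, are well known (see \cite{CHM,BS}).

\begin{proposition}\label{prop:sharp}
One has:
\begin{itemize}
\item[(i)] for $d=3,4,6,12$ there is a smooth surface of degree $d$ for which equality holds both in \eqref{eq:main} and in Corollary \ref{cor:star};
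\item[(ii)] for the Fermat surface of degree $d$, the two sides of \eqref{eq:main} differ by at most $8d(d-3)$, so their ratio tends to $1$ as $d\to\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\varphi$ be a binary form of degree $d$ with distinct roots, let $\mathcal G\subset\mathrm{PGL}_2(\mathbb C)$ be the stabilizer of its set of roots, and let $S$ be the smooth surface
$$
\varphi(x_0,x_1)=\varphi(x_2,x_3).
$$
Each of the two skew lines $x_0=x_1=0$ and $x_2=x_3=0$ meets $S$ in $d$ points. The $d^2$ lines joining a point of the first set to a point of the second lie on $S$, so these $2d$ points are star points. Moreover, every element of $\mathcal G$ has $d$ lifts to $\mathrm{GL}_2(\mathbb C)$ preserving $\varphi$, and the graphs of these lifts give $d\,|\mathcal G|$ further lines of $S$. Hence $N(S)\geq d(d+|\mathcal G|)$.

Take as roots three points, or the vertices of a regular tetrahedron, octahedron or icosahedron in the Riemann sphere. Then $d=3,4,6,12$, and $\mathcal G$ contains a group of order $6,12,24,60$ respectively, i.e., of order $6(d-2)$. So $N(S)\geq d(7d-12)$, and (i) follows from Theorem \ref{thm:main} and \eqref{eq:id}.

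The Fermat surface has $3d^2$ lines, and $d$ star points on each of the six edges of the coordinate tetrahedron. So the left hand side of \eqref{eq:main} is at least
$$
3d^2(3d-4)+18d(d-2)(d-3)=d(27d^2-94d+84)-8d(d-3),
$$
which proves (ii).
\end{proof}

\begin{remark}
For $d=3$, Corollary \ref{cor:bound} gives $27$, so \eqref{eq:main} is an equality for every smooth cubic. For $d=4,5$ it gives $70$ and $131$. These are weaker than the bounds $64$ and $127$ of \cite{Se,RS1,RS2}, whose proofs are specific to those degrees.
\end{remark}

\begin{remark}
Proposition \ref{prop:sharp} shows that the leading term of the right hand side of \eqref{eq:main} cannot be lowered. It does not show that the coefficient $9$ in Corollary \ref{cor:bound} is optimal, because for $d\geq 4$ the planar points of those examples give a positive contribution. The numbers $27$, $64$, $180$, $352$, $864$ of lines of the examples quoted in degrees $3,4,6,8,12$ are all equal to $d(7d-12)$. We have not been able to decide whether Corollary \ref{cor:star} holds without the hypothesis on the star points. If it did, it would determine $N_6$, $N_8$ and $N_{12}$.
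\end{remark}

\end{document}
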